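# Complete and nonexponential decay of density waves in weakly interacting arrays of identically disordered Hubbard chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hubbard chains that share one random potential and are coupled by a hopping $t'$ into an array of transverse dimension $d\ge2$, at infinite temperature and half filling. We prove that for $U\to0$ the density-wave correlation obeys a linearized Boltzmann equation at all values of the kinetic time $U^2\tau$. For every disorder strength and every $t'>0$ the density wave decays completely. In particular, the infinite-time imbalance is positive at $U=0$ but tends to zero as $U\to0$. The golden rule gives only the initial slope of the decay. The limiting decay law has a nonintegrable tail, so its zero-frequency relaxation rate vanishes.

## I. Introduction

Whether Anderson localization [1] survives interactions is the central question of many-body localization [2]. Cold-atom experiments test it by preparing a density wave (DW) and following the imbalance $I(\tau)$ between even and odd sites [3]. When chains with identical disorder are coupled, the imbalance persists without interactions and decays in their presence [4].

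Prelovšek [5] attributed this decay to collisions in which the transverse motion absorbs the energy mismatch between localized levels. Assuming thermalization and a weakly frequency-dependent memory function, he obtained a golden-rule rate $\Gamma\propto U^2$. Exact diagonalization of small ladders agrees qualitatively with the experiment [6]. For disordered systems taken to be diffusive, Pöpperl, Gornyi and Mirlin [7] found that coupling to slow modes gives the imbalance a power-law tail. None of these works controls the interacting dynamics of the infinite system at times $\tau\sim U^{-2}$.

Such control is difficult even without disorder. Building on Lukkarinen and Spohn [8], Madsen, Nam, Spohn and Tran [9] recently proved kinetic damping of the single-fermion propagator for spinless fermions. Their theorem allows finite temperature, but requires at least four dimensions and short kinetic times. It involves the collision frequency alone, whereas the decay of a DW requires the full collision operator.

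Here we derive the decay law from the Hamiltonian dynamics. For any disorder strength and any $t'>0$ we prove:

a) As $U\to0$, $I(\theta/U^2)$ converges, after averaging over any fixed interval of $\theta$, to a function $I_{\rm kin}(\theta)$ given by a linearized Boltzmann equation. There is no restriction on $\theta$.

b) $I_{\rm kin}(\theta)\to0$ as $\theta\to\infty$. The imbalance also vanishes if the long-time average is taken first and $U\to0$ second.

c) $\int_0^\theta I_{\rm kin}\ge c\sqrt\theta$ for large $\theta$, which excludes exponential decay.

The proof requires half filling and transverse dimension $d\ge2$, which includes the cubic lattice. It does not cover the planar array at quarter filling for which the rate was evaluated in Ref. [5].

Several of our tools have precedents. Resolvent hierarchies graded by degree are used for stochastic systems [10], and truncation in Majorana degree for fermions [11]. Invariance of the equilibrium state gives access to long kinetic times for hard spheres [12]. Our contact estimates adapt Kato smoothing and its few-body form [13], and the final averaging step follows Davies [14]. The new steps are the bound on the exact dynamics in Sec. III B and the exclusion of recollisions in Sec. III C.

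Section II defines the model. Section III derives the kinetic limit, Sec. IV obtains the decay law, and Sec. V concludes.

## II. Model

Sites are $x=(l,j)$, where $l\in\mathbb Z$ runs along a chain and $j\in\mathbb Z^d$ labels the chains. Up to a chemical potential, the Hubbard Hamiltonian is

$$H=H_0+UV,\qquad H_0=\sum_{xx's}\mathsf h_{xx'}c^\dagger_{xs}c_{x's},\qquad V=\sum_xV_x,\tag{1}$$

with $V_x=(n_{x\uparrow}-\frac12)(n_{x\downarrow}-\frac12)$, $U>0$ and $\mathsf h=\mathsf h^\parallel+\mathsf h^\perp$. The transverse part has dispersion $\tilde\epsilon_q=-2t'\sum_\mu\cos q_\mu$. The in-chain part has hopping $t>0$ and independent potentials $h_l$, uniform on $[-W,W]$ with $W>0$ and common to all chains.

We use the following facts about the 1D Anderson model [15]. Almost surely, $\mathsf h^\parallel$ has an orthonormal basis of real eigenfunctions $\phi_{ml}$. Its eigenvalues $\epsilon_m$ are simple and dense in $[-2t-W,2t+W]$. With $\mathbb E$ the disorder average,

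$$\mathbb E\sup_\tau\big|(e^{i\tau\mathsf h^\parallel})_{0l}\big|\le Ce^{-c|l|}.\tag{2}$$

The equilibrium state is the normalized trace. Put $\xi=(x,s,\sigma)$, with $\psi_\xi=\sqrt2c^\dagger_{xs}$ for charge $\sigma=+$ and $\psi_\xi=\sqrt2c_{xs}$ for $\sigma=-$. An extensive observable of degree $k$ is

$$X=(k!)^{-1/2}\sum X(\xi_1,\dots,\xi_k)\,\psi_{\xi_1}\cdots\psi_{\xi_k},\tag{3}$$

with an antisymmetric kernel. We call each argument a *line*.

Our kernels may depend on the potential. They are invariant under transverse translations, and change sign when all $l_a$ and the potential are shifted by one site. The squared norm per site is $\|X\|^2=\mathbb E\sum|X(\xi_1,\dots,\xi_k)|^2$, with the position of any one line held fixed. These kernels form a Hilbert space $\mathcal H_k$, and $\mathcal H=\mathcal H_2\oplus\mathcal H_4\oplus\cdots$. We also use kernels without antisymmetry, and write $\Pi$ for the antisymmetrizing projector.

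Up to a sign, $4V_x$ is the product of the four Majorana operators at $x$. Its commutator with a Majorana monomial is nonzero only if the monomial contains one or three of them, and then replaces these by the remaining three or one. Hence

$$\mathcal L=[H,\cdot]=\mathcal L_0+U(V_++V_-),\qquad \mathcal L_0=\sum_a\sigma_a\mathsf h_a .\tag{4}$$

Here $V_\pm$ changes the degree by $\pm2$, $V_-=V_+^\dagger$, and both have norm at most $k$ on $\mathcal H_k$.

Let $v_1$ apply the map $\psi\mapsto[V,\psi]$ to the first line. It creates lines $1,2,3$ on the same site, and $v_1^\dagger v_1=1/4$. We call the other lines *spectators*. With the normalization (3),

$$V_+=c_k\Pi v_1\quad\text{on }\mathcal H_k,\qquad c_k^2=k\binom{k+2}{3}.\tag{5}$$

The DW operator and the linear-response imbalance are

$$A=\sqrt2\sum_x(-1)^l(n_x-1),\qquad I(\tau)=\langle A,e^{i\tau\mathcal L}A\rangle,\tag{6}$$

with $I(0)=1$. Vectors of finite degree obey $\|\mathcal L^nX\|\le C^nn!\|X\|$. Thus $\mathcal L$ is essentially self-adjoint and $I$ is determined by its moments. These moments are local, so (6) is the thermodynamic limit of finite periodic samples.

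Let $\mathcal P$ project onto $\ker\mathcal L_0$ in $\mathcal H_2$. The part of the DW conserved at $U=0$ is $B=\mathcal PA$, with weight $I_0=\|B\|^2$.

## III. Density-wave decay: derivation

### A. Contact estimates

For a set $S$ of two or three lines, a *contact* $\Delta_S$ is a projector that fixes the differences of their transverse coordinates to prescribed values. Let $u_S(\tau)$ be the transverse evolution of these lines. The in-chain evolution commutes with every $\Delta_S$ and $u_S$.

We write $\langle\tau\rangle=1+|\tau|$ and $R_w=(w-i\mathcal L_0)^{-1}=\int_0^\infty e^{-w\tau}e^{i\tau\mathcal L_0}d\tau$. Constants $C$ may depend on $d,t,t',W$ and the prescribed differences, but not on $k,U,w$.

Let $S'$ be a triple that overlaps $S$, and put $\Omega_\tau=\Delta_Se^{i\tau\mathcal L_0}\Delta_{S'}$. We show that

$$\|\Omega_\tau\|\le C\langle\tau\rangle^{-2/3},\tag{7}$$

$$\|\Omega_\tau\|\le C\langle\tau\rangle^{-4/3}\qquad\text{if }|S|=3,\ |S\cap S'|\ge2,\tag{8}$$

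$$\int_M^\infty|\langle g,\Omega_\tau f\rangle|\,d\tau\le C\langle M\rangle^{-1/5}\|f\|\|g\|\qquad\text{if }|S|=3,\ M\ge0.\tag{9}$$

*Equations (7) and (8) for $S\ne S'$.* The transverse propagator $p_\tau(j)$ is a product of $d$ Bessel functions. Since $|J_n(z)|\le|z|^{-1/3}$ [16], we have $\|p_\tau\|_\infty\le C\langle\tau\rangle^{-2/3}$.

The evolution of each line outside $S\cap S'$ commutes with one of the two contacts and drops out of the norm. Fix the coordinates of these lines. Then $\Delta_{S'}$ pins every shared line. If $S\not\subset S'$, so does $\Delta_S$, and $\|\Omega_\tau\|\le\|p_\tau\|_\infty^{|S\cap S'|}$. If $S$ is a pair inside $S'$, then for some offset $r$,
$$\|\Omega_\tau\|^2\le\sum_j|p_\tau(j)p_\tau(j+r)|^2\le\|p_\tau\|_\infty^2 .$$

*Equation (8) for $S=S'$.* Fix the total momentum $q$ of the triple. The charges can be removed by shifting momenta by $\pi$. Take the first two momenta to be $\vartheta\pm\vartheta'$ and integrate over $\vartheta'$. Each transverse direction then contributes a factor
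$$\int_0^{2\pi}\frac{d\vartheta}{2\pi}\,J_r(2z\cos\vartheta)\,e^{ir'\vartheta}e^{iz\cos(q-2\vartheta)},$$
where $z=2t'\tau$ and $r,r'$ are fixed integers. We may take $z\ge1$.

The region $|\cos\vartheta|<z^{-1/3}$ gives $O(z^{-2/3})$, because $|J_r(y)|\le C|y|^{-1/2}$. Elsewhere use $J_r(y)=|y|^{-1/2}(a_+e^{iy}+a_-e^{-iy})+O(|y|^{-3/2})$. The remainder contributes $O(z^{-4/3})$. The main terms have amplitudes whose supremum and total variation are $O(z^{-1/3})$. Their phases $\Phi=\cos(q-2\vartheta)\pm2\cos\vartheta$ satisfy
$$|\Phi''|+|\Phi'''|\ge4-2\sqrt2 .$$
Van der Corput's lemma [16] gives a further factor $Cz^{-1/n}$ on any interval where $|\Phi^{(n)}|$ is bounded below, for $n=2,3$. A bounded number of such intervals covers the region. Each direction thus contributes $O(z^{-2/3})$ uniformly in $q$, which proves (8) for $d\ge2$.

*Equation (9).* By (8), only $S'=\{1,2,3\}$, $S=\{1,4,5\}$ needs an argument. Up to a commuting unitary,
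$$\Omega_\tau=(u_{23}\Delta_{23})\,N_\tau\,(\Delta_{45}u_{45}),\qquad N_\tau=\Delta_{14}u_1\Delta_{12}.$$
For a pair with total momentum $P$, define $\varrho=\prod_\mu|\sin P_\mu|^{-1/4}$, which lies in $L^3$. The operator $\Delta u(\tau)\Delta$ of the pair multiplies by $\prod_\mu J_0(2z\cos\frac{P_\mu}2)$, with sines in place of cosines for opposite charges. Hence $\|\varrho^{-1}\Delta u(\tau)\Delta\varrho^{-1}\|\le C\langle\tau\rangle^{-1}$. The $TT^*$ argument and Young's inequality in time give
$$\int_M^{2M}\|\varrho^{-1}\Delta u(\tau)f\|^2d\tau\le C\ln(2+M)\|f\|^2 .$$

At fixed $q_3,q_5,q_6,\dots$, the operator $N_\tau$ maps functions of $q_4$ to functions of $q_2$. Its kernel has modulus one and its $L^2$ operator norm is $\|p_\tau\|_\infty$. By Riesz–Thorin interpolation, its $L^{6/5}\to L^6$ norm is at most $\|p_\tau\|_\infty^{1/3}$. Hölder's inequality then gives
$$\|\varrho_{23}N_\tau\varrho_{45}\|\le C\langle\tau\rangle^{-2/9}.$$
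By Cauchy–Schwarz, the interval $[M,2M]$ contributes at most $CM^{-2/9}\ln(2+M)\|f\|\|g\|$. Summing over dyadic intervals proves (9).

*Consequences.* For a triple $S$, the same $TT^*$ argument turns (8) into

$$\int\|\Delta_Se^{i\tau\mathcal L_0}f\|^2d\tau\le C\|f\|^2,\qquad\Big\|\int u_S(\tau)\Delta_Sf(\tau)\,d\tau\Big\|^2\le C\int\|f(\tau)\|^2d\tau.\tag{10}$$

In particular, $\|\Delta_SR_w\|$ and $\|R_w\Delta_S\|$ are at most $Cw^{-1/2}$. If $S$ is a pair or triple of spectators, the second inequality, applied to lines $1,2,3$, gives

$$\|\Delta_Se^{i\tau_0\mathcal L_0}R_wv_1Y\|^2\le C\int_0^\infty e^{-2w\tau}\|\Delta_Se^{i(\tau_0+\tau)\mathcal L_0}Y\|^2d\tau.\tag{11}$$

Now expand the antisymmetrizer in (5) over the $\binom{k+2}3$ choices of the triple that $V_-$ merges. For $Y\in\mathcal H_k$,

$$\big\|V_-R_wV_+Y-k\Pi v_1^\dagger R_wv_1Y\big\|\le c_k^2\max_{S\ne\{1,2,3\}}\|\Delta_SR_wv_1Y\|,\tag{12}$$

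where $\Delta_S$ runs over triple contacts with zero differences. The right side describes recollisions. Equations (9)–(12) imply, on $\mathcal H_k$,

$$\|V_-R_w\|\le Ck^2w^{-1/2},\qquad\|V_-R_wV_+\|\le Ck^4.\tag{13}$$

### B. A bound on the exact dynamics

From now on $\eta=\kappa U^2$, with $\kappa>0$ fixed. Suppose $\|Q\|\le1$ and $\|\mathcal LQ\|\le\eta$. We show that the components $Q_k\in\mathcal H_k$ obey

$$a_k:=\|V_-Q_k\|\le C_\kappa k^4U,\qquad k\ge4.\tag{14}$$

For any $w>0$, Eq. (4) gives
$$Q_k=R_w\big[wQ_k-i(\mathcal LQ)_k+iUV_-Q_{k+2}\big]+iUR_wV_+Q_{k-2}.$$
Apply $V_-$, use (13), and choose $w=\eta+Ua_{k+2}$. Then
$$a_k\le Ck^2\sqrt{\eta+Ua_{k+2}}+Ck^4U .$$
The number $\bar a=\sup_ka_k/(k^4U)$ is finite because $a_k\le k$. It satisfies $\bar a\le C\sqrt{\kappa+\bar a}+C$, so it is bounded independently of $U$. This proves (14).

### C. Absence of recollisions

Define the self-energies

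$$\Sigma_2=\int_0^\infty V_-e^{i\tau\mathcal L_0}V_+\,d\tau,\qquad\Sigma_k=k\Pi\int_0^\infty v_1^\dagger e^{i\tau\mathcal L_0}v_1\,d\tau\quad(k\ge4).\tag{15}$$

Both integrals converge in norm by (8), since two triples among four lines share at least two lines. Thus $\|\Sigma_k\|\le\lambda k$ for a constant $\lambda$. Also $\operatorname{Re}\Sigma_k\ge0$, because $\operatorname{Re}R_w\ge0$. Therefore $G_k=(\eta-i\mathcal L_0+U^2\Sigma_k)^{-1}$ has norm at most $1/\eta$.

For $X\in\mathcal H_2$ with $\|X\|\le1$, put

$$Y_2=\eta G_2X,\qquad Y_{k+2}=iUG_{k+2}V_+Y_k.\tag{16}$$

We will show that, for each fixed $k$ and in norm,

$$V_-Y_{k+2}=iU\Sigma_kY_k+o(U)\qquad(U\to0).\tag{17}$$

Call a bounded family $Y=Y(U)$ of degree $k\ge4$ *outgoing* if, as $U\to0$,

$$\sup_{0\le\tau\le\theta/U^2}\|\Delta e^{i\tau\mathcal L_0}Y\|\to0,\qquad\int_0^{\theta/U^2}\|\Delta'e^{i\tau\mathcal L_0}Y\|^2d\tau\to0\tag{18}$$

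for every $\theta>0$, every pair contact $\Delta$ and every triple contact $\Delta'$. Outgoing families form a vector space that is invariant under permutations of lines. By (10), it is closed under norm limits that are uniform in $U$. We need three further properties.

*(i) $\Sigma_k$ and $U^2G_k$ preserve outgoing families.* For fixed charges, $v_1^\dagger e^{i\tau\mathcal L_0}v_1$ is a transverse convolution with a summable kernel, times an operator on the spin and in-chain variables. Hence $\Sigma_k$ is a norm limit of finite sums of transverse shifts multiplied by such operators. These commute with the transverse evolution, and a shift turns one contact into another. This proves the claim for $\Sigma_k$.

For any $\kappa'>0$, the operator $r=U^2R_{\kappa'U^2}$ averages forward evolutions over times of order $U^{-2}$, so it preserves (18). For large $\kappa'$,
$$\|\kappa'-\kappa-\Sigma_k\|^2\le(\kappa'-\kappa)^2+\|\Sigma_k\|^2<\kappa'^2 .$$
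The series $U^2G_k=\sum_{n\ge0}[r(\kappa'-\kappa-\Sigma_k)]^nr$ therefore converges uniformly in $U$, which proves the claim for $U^2G_k$.

*(ii) $Z=UR_\eta v_1Y$ is outgoing if $Y$ is outgoing, or if $Y$ is bounded and of degree two.* The family $Z$ is bounded by (10). There are three types of contact.

- For a pair containing a new line, (7) gives $\|\Delta e^{i\tau\mathcal L_0}Z\|\le CU\eta^{-1/3}\|Y\|=O(U^{1/3})$ for all $\tau\ge0$.
- For a triple containing a new line, (9) gives $\|\Delta'e^{i\tau\mathcal L_0}Z\|\le CU\langle\tau\rangle^{-1/5}\|Y\|$. The integral in (18) is then $O(U^{4/5})$.
- Contacts among spectators occur only for $k\ge4$. For these, (11) and dominated convergence transfer (18) from $Y$ to $Z$.

*(iii) If $Y$ is outgoing, the right side of (12) at $w=\eta$ tends to zero.* For a triple of spectators this follows from (11) and (18). Any other triple contains a new line and a spectator $b$. By (9), times $\tau>M$ in $R_\eta$ contribute $O(M^{-1/5})$. For $\tau\le M$, the part of $Y$ with $|j_1-j_b|>D$ contributes an amount that vanishes as $D\to\infty$, uniformly in $U$, because $p_\tau$ has uniformly summable tails. The remaining part of $Y$ is a finite sum of pair contacts applied to $Y$, and tends to zero by (18). Let $U\to0$, then $D\to\infty$, then $M\to\infty$.

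We can now prove (17). The resolvent identity gives
$$Y_{k+2}=(1-U^2G_{k+2}\Sigma_{k+2})\,iUR_\eta V_+Y_k .$$
By (i), (ii) and induction, every $Y_k$ with $k\ge4$ is outgoing. The other form of the resolvent identity gives
$$V_-Y_{k+2}=iUV_-R_\eta V_+Y_k-U^2V_-R_\eta\Sigma_{k+2}Y_{k+2}.$$
The first term equals $iU\Sigma_kY_k+o(U)$, by (15) for $k=2$ and by (12) and (iii) for $k\ge4$. In the second term $Z=\Sigma_{k+2}Y_{k+2}$ is outgoing, so
$$\|V_-R_\eta Z\|\le c_k\eta^{-1/2}\Big(\int_0^\infty e^{-\eta\tau}\|\Delta_{123}e^{i\tau\mathcal L_0}Z\|^2d\tau\Big)^{1/2}=o(1/U).$$
This establishes (17).

### D. Kinetic limit

We first show that little weight reaches high degrees. Let $F_k=\operatorname{Re}\langle Y_k,\Sigma_kY_k\rangle$, so that $0\le F_k\le\lambda k\|Y_k\|^2$. Take the real part of the scalar product of $G_{k+2}^{-1}Y_{k+2}=iUV_+Y_k$ with $Y_{k+2}$, and use (17):

$$\kappa\|Y_{k+2}\|^2+F_{k+2}=F_k+o(1).\tag{19}$$

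Thus $[1+\kappa/(\lambda(k+2))]F_{k+2}\le F_k+o(1)$. Iterating this inequality and using (19) once more,

$$\limsup_{U\to0}\|Y_K\|\le C_\kappa K^{-\kappa/(4\lambda)}.\tag{20}$$

By (16) and (17), the finite sum $Y=Y_2+\dots+Y_K$ satisfies
$$(\eta-i\mathcal L)Y=\eta X-U^2\Sigma_KY_K-iUV_+Y_K+o(U^2).$$
Take the scalar product with $Q=\eta(\eta+i\mathcal L)^{-1}X$ and divide by $\eta$. This $Q$ obeys (14), so $|\langle Q,V_+Y_K\rangle|\le C_\kappa K^4U\|Y_K\|$. Therefore
$$\limsup_{U\to0}\big|\langle X,\eta(\eta-i\mathcal L)^{-1}X\rangle-\langle X,\eta G_2X\rangle\big|\le C_\kappa K^{4-\kappa/(4\lambda)}.$$
For $\kappa>16\lambda$ we let $K\to\infty$, and the left side is zero.

On $\mathcal H_2$, $\eta R_\eta\to\mathcal P$ strongly. The expansion of $\eta G_2$ in $\Sigma_2$ converges uniformly in $U$, since $\kappa>\|\Sigma_2\|$. Taking the limit term by term gives

$$\langle X,\eta(\eta-i\mathcal L)^{-1}X\rangle\to\langle\mathcal PX,\kappa(\kappa+\mathcal M)^{-1}\mathcal PX\rangle,\qquad\mathcal M=\mathcal P\Sigma_2\mathcal P.\tag{21}$$

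Both sides are Laplace transforms, in $\theta=U^2\tau$, of uniformly bounded functions. The exponentials $e^{-\kappa\theta}$ with $\kappa>16\lambda$ span a dense subspace of $L^1(0,\infty)$. The restriction on $\kappa$ therefore imposes none on $\theta$.

**Theorem 1.** *Let $d\ge2$ and $t'>0$. For every $X\in\mathcal H_2$ and every $\rho\in L^1(0,\infty)$,*

$$\lim_{U\to0}\int_0^\infty\rho(\theta)\langle X,e^{i\theta\mathcal L/U^2}X\rangle\,d\theta=\int_0^\infty\rho(\theta)\langle\mathcal PX,e^{-\theta\mathcal M}\mathcal PX\rangle\,d\theta.\tag{22}$$

*In particular, the imbalance converges in this sense to $I_{\rm kin}(\theta)=\langle B,e^{-\theta\mathcal M}B\rangle$.*

For $X=B$ no averaging is needed. Indeed, $\|e^{i\tau\mathcal L}B-B\|\le2\|B-Q\|+\eta|\tau|$, and $\|B-Q\|^2=\operatorname{Re}\langle B,B-Q\rangle$ has a limit of order $1/\kappa$ by (21). The correlation of $B$ is thus asymptotically equicontinuous in $\theta$, and converges uniformly on bounded intervals.

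## IV. Decay law: results

### A. Collision operator and initial rate

The operator $\mathcal M$ respects charge conservation and spin rotations. Since the $\epsilon_m$ are simple, the neutral spin singlets in the range of $\mathcal P$ have the form
$$X_f=\sqrt2\sum_{mqs}f_m(q)\big(\tilde n_{mqs}-\tfrac12\big),\qquad\|X_f\|^2=\operatorname{Av}\sum_m\int dq\,|f_m(q)|^2 .$$
Here $\tilde n_{mqs}$ is the occupation of the state $\phi_{ml}e^{iq\cdot j}$, with energy $E_m(q)=\epsilon_m+\tilde\epsilon_q$. Momentum integrals are normalized, and $\operatorname{Av}\sum_m=\mathbb E\sum_m\phi_{m0}^2$ is the sum per site. The DW $B$ corresponds to $f_m=b_m=\sum_l(-1)^l\phi_{ml}^2$.

Put $\chi_{mn}^{m'n'}=\sum_l\phi_{ml}\phi_{nl}\phi_{m'l}\phi_{n'l}$ and
$$[f]=f_m(q_1)+f_n(q_2)-f_{m'}(q_3)-f_{n'}(q_1+q_2-q_3).$$
In $[V,X_f]$, each antisymmetrized four-fermion monomial has coefficient $\sqrt2\,\chi[f]$ and squared norm $1/16$. The free correlation of $[V,X_f]$ is even in time, by exchange of incoming and outgoing states. Thus (15) gives

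$$\langle X_f,\mathcal MX_f\rangle=\frac\pi8\operatorname{Av}\sum_{mnm'n'}(\chi_{mn}^{m'n'})^2\int dq_1dq_2dq_3\,\big|[f]\big|^2\,\delta([E]).\tag{23}$$

The delta function is a limit of Lorentzians. The limit can be taken term by term, because $\sum_{nm'n'}\chi^2=1$ and the proof of (8) bounds each one-momentum marginal uniformly.

In this sector $\mathcal M$ is therefore bounded, self-adjoint and nonnegative, and $I_{\rm kin}$ is a positive mixture of exponentials. We show in Sec. IV C that $I_0>0$. Jensen's inequality gives $I_{\rm kin}(U^2\tau)\ge I_0e^{-\Gamma\tau}$, where the initial rate is

$$\Gamma=\frac{\pi U^2}{8I_0}\operatorname{Av}\sum_{mnm'n'}(\chi_{mn}^{m'n'})^2\,[b]^2\,\tilde{\mathcal D}(\epsilon_m+\epsilon_n-\epsilon_{m'}-\epsilon_{n'}).\tag{24}$$

Here $\tilde{\mathcal D}(\omega)=\int dq_1dq_2dq_3\,\delta(\omega+[\tilde\epsilon])$. If one replaces $b_m$ by $(-1)^m$ and keeps only terms with three equal indices, each odd distance contributes $4\pi U^2\chi^2\tilde{\mathcal D}$. This is the formula of Ref. [5] at half filling.

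### B. Complete decay

A positive initial rate does not exclude a frozen remainder. Let $I_\infty(U)=\lim_{\tau\to\infty}\tau^{-1}\int_0^\tau I$, so that $I_\infty(0)=I_0$.

**Theorem 2.** *For $d\ge2$ and all $W,t,t'>0$,*

$$\lim_{\theta\to\infty}I_{\rm kin}(\theta)=0,\qquad\lim_{U\to0^+}I_\infty(U)=0.\tag{25}$$

*Proof.* Suppose $\mathcal MX_f=0$. By (23), almost surely $[f]=0$ almost everywhere on the energy shell of each process with $\chi\ne0$. We use the processes $(m,m)\to(n,n)$, which move two fermions of opposite spin together.

Their matrix element $\sum_l\phi_{ml}^2\phi_{nl}^2$ is always positive. An eigenfunction cannot vanish on two consecutive sites, so disjoint supports would force $\phi_m$ to vanish on every second site. The eigenvalue equation at those sites would give $\phi_{m,l+1}=-\phi_{m,l-1}$, which contradicts normalizability.

First take $n=m$. We adapt Spohn's argument for collision invariants [17]. The sum $f_m(p)+f_m(q)$ depends only on $p+q$ and $\tilde\epsilon_p+\tilde\epsilon_q$. It is therefore annihilated by every smooth divergence-free vector field that preserves these quantities. For $\mu\ne\nu$ this gives, in the sense of distributions,
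$$(\sin p_\mu-\sin q_\mu)\big(\partial_\nu f_m(p)-\partial_\nu f_m(q)\big)=(\sin p_\nu-\sin q_\nu)\big(\partial_\mu f_m(p)-\partial_\mu f_m(q)\big).$$
Multiply by $\sin q_\mu$ and integrate over $q$:
$$\partial_\nu f_m(p)=2\sin p_\nu\int dq\,\sin q_\mu\,\partial_\mu f_m(q)+\text{const}.$$
The constant vanishes by periodicity. Integrating against $\sin p_\nu$ shows that the coefficient is the same in all directions. Hence $f_m(q)=\alpha_m+\beta_mE_m(q)$.

Next take $|\epsilon_m-\epsilon_n|<4dt'$. At total momentum near zero, the transverse energy of a pair covers nearly all of $(-4dt',4dt')$. The process $(m,m)\to(n,n)$ is thus allowed for an open interval of total energies $E$. On that interval $2\alpha_m+\beta_mE=2\alpha_n+\beta_nE$, so $\alpha_m=\alpha_n$ and $\beta_m=\beta_n$.

The eigenvalues are dense in an interval, so any two are connected by finitely many such steps. Thus $f_m(q)=\alpha+\beta E_m(q)$ for all $m$. The coefficients $\alpha,\beta$ change sign when the potential is shifted by one site. They are invariant under the shift by two sites, which is ergodic, so they are constant and hence zero.

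Therefore $\mathcal M$ has no kernel in this sector, and the spectral theorem gives the first limit. For the second, $I_\infty(U)$ is the zero-frequency weight of a positive spectral measure. For every $\kappa>0$, Theorem 1 gives
$$I_\infty(U)\le\eta\int_0^\infty e^{-\eta\tau}I(\tau)\,d\tau\ \xrightarrow{U\to0}\ \kappa\int_0^\infty e^{-\kappa\theta}I_{\rm kin}(\theta)\,d\theta .$$
The right side tends to zero as $\kappa\to0$. ∎

### C. Long-time tail

In a random potential the DW overlaps with long-wavelength fluctuations of the energy density. This is a coupling to slow modes of the kind discussed in Ref. [7]. We turn it into a bound without assuming diffusion.

**Theorem 3.** *Under the same assumptions, there is $c>0$ such that for all large $\theta$,*

$$\frac1\theta\int_0^\theta I_{\rm kin}(\theta')\,d\theta'\ge\frac c{\sqrt\theta}.\tag{26}$$

*In particular, $I_0>0$.*

*Proof.* For an integer $\ell\ge1$ put
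$$g_l=\sum_r\big(1-|l-r|/\ell\big)_+(-1)^rh_r .$$
Each increment $g_{l+1}-g_l$ is $\ell^{-1}$ times a sum of $2\ell$ independent bounded centered variables. Hence
$$\mathbb Eg_0h_0=W^2/3,\qquad\mathbb Eg_0^2\le C\ell,\qquad\mathbb E|g_l-g_0|^4\le Cl^4/\ell^2 .$$
Let $Z\in\mathcal H_2$ be $\sqrt2$ times the traceless second quantization of $\frac12(g\mathsf h+\mathsf hg)$. Then $\langle A,Z\rangle=W^2/3$ and $\|Z\|^2\le C\ell$.

The observable $Z$ is nearly conserved at $U=0$. The mean ergodic theorem, followed by Cauchy–Schwarz and (2), gives
$$\|Z-\mathcal PZ\|^2\le\sup_\tau\|e^{i\tau\mathcal L_0}Z-Z\|^2\le C\sup_\tau\mathbb E\sum_l|g_l-g_0|^2\big|(e^{i\tau\mathsf h^\parallel})_{0l}\big|^2\le C/\ell .$$

It is also nearly conserved in collisions. The bonds at $x$ enter $Z$ with weight $g_l$, up to corrections $\frac12(g_{l\pm1}-g_l)$ on the two in-chain bonds. Therefore
$$V_+Z=-\mathcal L_0\Big(\sqrt2\sum_xg_lV_x\Big)+Z',\qquad\|Z'\|^2\le C/\ell,$$
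where all four lines of $Z'$ lie in one chain. Since $\|R_w\mathcal L_0\|\le1$ and $Z'=\Delta_{123}Z'$, Eq. (10) gives
$$\operatorname{Re}\langle Z,\Sigma_2Z\rangle=\lim_{w\to0}w\|R_wV_+Z\|^2\le C/\ell .$$
The form $\operatorname{Re}\Sigma_2$ is bounded and nonnegative. For large $\ell$, the vector $X=\mathcal PZ$ thus satisfies
$$|\langle B,X\rangle|\ge W^2/6,\qquad\|X\|^2\le C\ell,\qquad\langle X,\mathcal MX\rangle\le C/\ell .$$
Cauchy–Schwarz with $\ell=\lceil\sqrt\theta\rceil$ now gives

$$\frac1\theta\int_0^\infty e^{-\theta'/\theta}I_{\rm kin}(\theta')\,d\theta'=\langle B,(1+\theta\mathcal M)^{-1}B\rangle\ge\frac{|\langle B,X\rangle|^2}{\langle X,(1+\theta\mathcal M)X\rangle}\ge\frac{c'}{\sqrt\theta}.\tag{27}$$

Since $I_{\rm kin}$ is nonincreasing, the left side is at most $(1-e^{-1})^{-1}$ times the average in (26). ∎

To compare with the memory-function approach, define $\gamma(\kappa)$ by
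$$\langle B,(\kappa+\mathcal M)^{-1}B\rangle=\frac{I_0}{\kappa+\gamma(\kappa)} .$$
By Theorem 1, $U^2\gamma(\kappa)$ is the weak-coupling relaxation rate at the frequency $\omega=i\kappa U^2$. It approaches the golden-rule value (24) as $\kappa\to\infty$. For small $\kappa$, however, (27) gives $\gamma(\kappa)\le C\sqrt\kappa$. The memory function thus varies strongly on the scale $\omega\sim U^2$, and no single rate describes the decay.

### D. Generalizations

Section III uses only that the potential is bounded and stationary. Theorem 1 therefore also holds for the phase-averaged Aubry–André potential used in the experiment [4]. For irrational frequency, the proof of Theorem 2 carries over whenever the chain has pure point spectrum for almost every phase and all spectral gaps are smaller than $4dt'$. Theorem 3 uses independence of the $h_l$, and we do not claim it in that case.

Section III also allows $t=W=0$. Equation (22) then gives the linearized kinetic equation for the momentum occupations of the clean Hubbard model in $d\ge2$, at all kinetic times.

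Two restrictions remain. For $d=1$, the bound (8) weakens to $\tau^{-2/3}$, which is not integrable. This reflects a real effect, since the golden-rule linewidth of one-dimensional lattice fermions diverges [18]. Away from half filling, $\mathcal L$ contains an additional degree-preserving interaction that the estimates above do not control.

## V. Conclusions

For identically disordered Hubbard chains in arrays with $d\ge2$, we have derived the weak-coupling decay of a DW at infinite temperature and half filling, without assuming ergodicity or molecular chaos. The mechanism proposed in Ref. [5] removes the entire imbalance, however strong the disorder and however small the fixed inter-chain hopping. The nonergodicity parameter $I_\infty(U)$ is consequently discontinuous at $U=0$.

The relaxation occurs on the time scale $U^{-2}$ and begins with the golden-rule slope (24). At long kinetic times its time average falls no faster than $(U^2\tau)^{-1/2}$, so a lifetime obtained from an exponential fit depends on the fitting window. A matching upper bound on the tail remains open, as do the planar array, other fillings and strong interactions.
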